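\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\R}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\gL}{\Lambda}
\newcommand{\ox}{\otimes}
\newcommand{\x}{\times}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Hom}{Hom}
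\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{The Riemann-Hilbert correspondence for irregular microdifferential systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We establish a Riemann-Hilbert correspondence for holonomic microdifferential systems with arbitrary singularities, in any dimension. Such a system is equivalent to a microlocal perverse sheaf with Stokes filtrations on its vanishing cycles. These filtrations are given at the generic points of the support, and they are subject to a condition on one-parameter families of functions. As a consequence, holonomic $\D$-modules are classified by ordinary perverse sheaves with Stokes filtrations on their vanishing cycles.

{\def\thefootnote{\relax}
\footnote{\hskip-0.6cm
{\it Mathematics Subject Classification\/}: 35A27, 32C38, 34M40.\newline
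{\it Key words\/}: D-modules, irregularity, microlocal, Stokes filtration.}}

\section*{Introduction}

Kashiwara and Kawai \cite{KK} proved that a holonomic microdifferential module becomes isomorphic to a regular one once operators of infinite order are allowed. The regular modules are in turn classified by microlocal perverse sheaves \cite{And,Was}. What must be added to the perverse sheaf in order to recover the module?

Laurent \cite{Lau} showed that regularity along all the leaves of a conic lagrangian foliation implies regularity. So one foliation is enough to detect the irregularity. We show that one foliation is also enough to reconstruct it, provided that a Stokes filtration is recorded on the leaves, and we determine which filtrations occur.

Let $\M$ be a holonomic module, $F$ its microlocal perverse sheaf and $\gL$ its support. If a function $f$ has a Morse critical point with respect to $\gL$, the vanishing cycles of $F$ for $f$ form a local system on a circle, on which $\M$ defines a Stokes filtration. At the generic points of $\gL$ these filtrations vary continuously with $f$, and their exponential factors obey the rule of stationary phase. We call such data a \emph{Stokes structure} on $F$. When Morse functions degenerate in a one-parameter family, the vanishing cycles fit into a local system on a surface. The structure is \emph{admissible} if the filtration always extends to a blow-up of this surface. Our main result is theorem \ref{thm:main}:

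\emph{On any open subset of $P^*X$, the category of holonomic $\E_X$-modules is anti-equivalent to the category of microlocal perverse sheaves with an admissible Stokes structure.}

No data besides $F$ are attached to the singular points of $\gL$. The only blow-ups involved are blow-ups of points on surfaces, whatever the dimension of $X$. From this result we deduce theorem \ref{thm:D}:

\emph{The category of holonomic $\D_X$-modules is anti-equivalent to the category of perverse sheaves on $X$ with an admissible Stokes structure.}

In dimension one, microdifferential modules were described in this way by Malgrange \cite{Mal91}. In higher dimension the microlocal correspondence is due, for regular modules, to Andronikof \cite{And} and Waschkies \cite{Was}. C\^ot\'e, Kuo, Nadler and Shende \cite{CKNS} extended it to contact manifolds, still for regular modules. We know of no earlier correspondence for irregular microdifferential modules in dimension greater than one. For irregular $\D$-modules, D'Agnolo and Kashiwara \cite{DK} obtained a fully faithful functor to enhanced ind-sheaves, whose image was described by Mochizuki \cite{Moc22} and Kuwagaki \cite{Kuw}. Our classification is of a different kind and does not use these results, but the idea of testing on curves comes from \cite{Moc22}. We deal with abelian categories only, and we do not treat general contact manifolds.

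The proof replaces a module in generic position by a meromorphic connection, its partial Laplace transform. This relies on a theorem of Bj\"ork \cite{Bj}, and is close to constructions of Malgrange \cite{Mal83} and Douai-Sabbah \cite{DS}. The connection is rebuilt from its Stokes filtration with the help of the extension theorems for coherent sheaves. Extension across codimension three was used in a similar way by Malgrange \cite{Mal96} and by Kashiwara-Vilonen \cite{KV}.

Sections 1 and 2 collect the known results on connections and on microdifferential modules, together with an extension criterion. Section 3 constructs the Laplace transform and compares its morphisms with those of infinite order. Stokes structures are defined in section 4 and the main theorem is proved in section 5. Section 6 deals with $\D$-modules. Section 7 gives examples, and a Stokes structure which is not admissible.

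\section{Stokes filtrations}

Let $S$ be a complex manifold and $\Delta$ a small disc with coordinate $z$. We put $\tau=1/z$ and identify local systems on $S\x\Delta^*$ with local systems on $S\x S^1$. A \emph{connection} is a coherent $\CO_{S\x\Delta}[z^{-1}]$-module $V$ with an integrable connection. Its stalks are projective modules. A \emph{lattice} is a coherent $\CO$-submodule which generates $V$. We denote by $\Sol(V)$ the local system of $\D$-linear maps $V\to\CO$ on $z\ne0$.

An \emph{exponential factor} is a finite sum $g=\sum g_k(s)\tau^k$, where the $k$ are positive rational numbers and the $g_k$ are holomorphic. A finite set of factors is \emph{good} if the leading coefficient of each nonzero difference vanishes nowhere. We write $g\le g'$ at a point of $S\x S^1$ if $e^{g-g'}$ is bounded near this point.

\begin{defin}
A \emph{Stokes filtration} on a local system $L$ on $S\x S^1$ is a family of subsheaves $L_{\le g}$ with the following property. Locally, there are a good set $\{g_i\}$ and a decomposition $L=\bigoplus L_i$ such that $L_{\le g}=\bigoplus_{g_i\le g}L_i$ at each point.
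\end{defin}

A connection is \emph{good} with factors $g_i$ if the $g_i$ form a good set and if, after a ramification $z^{1/N}$, its formal completion along $z=0$ has a basis $e_i$ such that
\begin{equation}\label{equ:good}
(\partial_s-\partial_sg_i)e_i,\quad (z\partial_z-z\partial_zg_i)e_i\ \in\ \textstyle\sum_j\CO_S[[z^{1/N}]]\,e_j .
\end{equation}
By the splitting lemma, this amounts to the usual good formal decomposition. The following facts are in \cite{Mal83,Mal96}, \cite[Ch.~2--4]{Moc11} and \cite[Ch.~10--12]{Sab}.

\begin{thm}\label{thm:stokes}\
\begin{enumerate}
\item A connection is good outside a nowhere dense analytic subset of $S$.
\item Locally on $S\x S^1$, a good connection has a fundamental matrix $H\cdot\mathrm{diag}(e^{g_i})$, where $H$ and $H^{-1}$ have moderate growth. The solutions $v$ such that $e^{-g}v$ has moderate growth define a Stokes filtration on $\Sol(V)$. Each Stokes filtration comes from a unique good connection. If $S$ is a point, morphisms of connections correspond exactly to filtered morphisms.
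\item If $S$ is connected, two Stokes filtrations on $L$ which have the same factors and agree for one value of $s$ are equal.
\item Every connection has a canonical reflexive lattice. Where the connection is good, this lattice is locally free and commutes with restriction to submanifolds of $S$. It is stable under $z^2\partial_z$ and $z\partial_s$ if the factors have degree at most $1$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:baire}
Let $S$ be connected and let $\psi:V\to V'$ be a horizontal morphism defined on $S\x\Delta^*$. If it preserves the Stokes filtrations of the fibers for all $s$ in a nonempty open set, it is meromorphic.
\end{lem}

\begin{proof}
Locally $\Hom(V,V')$ is a direct summand of a free module, so $\psi$ has coordinates $\sum\psi_k(s)\tau^k$. For each $s$ in the open set, $\psi_k(s)=0$ for $k$ large. By Baire's theorem and analytic continuation, $\psi_k\equiv0$ for $k$ large.
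\end{proof}

Let $(C,s')$ be a germ of smooth curve and $L$ a local system on $C\x\Delta^*$, with a Stokes filtration on $\{s\}\x S^1$ for each $s\ne s'$.

\begin{defin}
These filtrations are \emph{resolvable} if there is a finite sequence $e$ of point blow-ups above $(s',0)$ such that they extend to a good Stokes filtration of $L$ along the normal crossing divisor $e^{-1}(\{z=0\})$.
\end{defin}

A good Stokes filtration along a normal crossing divisor is a filtration of $L$ on the real blow-up which is locally graded by a good set of ramified polar parts \cite{Moc11,Sab}. So the condition involves no differential equation. Turning points on surfaces can be resolved by point blow-ups \cite{Ked,Moc11}, and good Stokes filtrations correspond to good connections \cite[Ch.~4]{Moc11}, \cite[Ch.~12]{Sab}. Hence \emph{the filtrations are resolvable if and only if they come from a connection on $C\x\Delta$}.

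\begin{thm}\label{thm:siu}\
\begin{enumerate}
\item \emph{(Siu \cite{Siu71})} Let $U$ be a domain and $E$ a vector bundle on $U\x(\Delta^2\setminus\{0\})$. If the restriction of $E$ to each slice extends to a coherent sheaf on $\Delta^2$, then $E$ extends to a reflexive coherent sheaf on $U\x\Delta^2$.
\item \emph{(Trautmann, Frisch-Guenot, Siu \cite{FG,Siu69})} A reflexive coherent sheaf on a manifold extends to a reflexive coherent sheaf across any analytic subset of codimension at least $3$.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:extend}
Let $Z$ be a hypersurface of $S$ and $L$ a local system on $S\x\Delta^*$. Suppose that $L$ has a Stokes filtration over $S\setminus Z$, with factors of degree at most $1$, which is resolvable on each germ of curve transversal to $Z$ at a smooth point. Then it comes from a connection on $S\x\Delta$ having a lattice stable under $z^2\partial_z$ and $z\partial_s$.
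\end{prop}

\begin{proof}
By theorem \ref{thm:stokes} we get a connection on the complement of $Z\x\{0\}$. Its canonical lattice $E$ is a vector bundle there. Let $C$ be a transversal curve. The filtration on $C$ comes from a connection on $C\x\Delta$, which agrees with ours outside the center by lemma \ref{lem:baire}. The canonical lattice of this connection is therefore a coherent extension of $E|_{C\x\Delta}$.

By theorem \ref{thm:siu}(1), $E$ extends across the smooth part of $Z\x\{0\}$. The local extensions are reflexive, hence they glue. What remains has codimension at least $3$ in $S\x\Delta$, and theorem \ref{thm:siu}(2) applies. The operators $z^2\partial_z$ and $z\partial_s$ extend because the resulting sheaf is reflexive.
\end{proof}

\section{Microdifferential modules and test functions}

Let $X$ be a complex manifold of dimension $n$. Except in section \ref{sect:D}, the rings $\E_X\subset\E_X^\infty$ of microdifferential operators of finite and infinite order \cite{SKK} are regarded as sheaves on $P^*X$. The second is faithfully flat over the first, and we write $\M^\infty=\E_X^\infty\ox_{\E_X}\M$. A \emph{lattice} of $\M$ is a coherent submodule over the ring $\E_X(0)$ of operators of order $0$ which generates $\M$.

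\begin{thm}[{\cite[Th.~5.2.1, 6.1.3]{KK}, \cite[Th.~3.6.5]{Was}}]\label{thm:KK}
For each holonomic module $\M$ there is a unique regular holonomic $\R\subset\M^\infty$ with $\R^\infty=\M^\infty$. It is functorial for $\E_X^\infty$-linear maps. The category of regular holonomic modules is anti-equivalent to that of microlocal perverse sheaves.
\end{thm}

We denote by $F(\M)$ the microlocal perverse sheaf of $\R$. Thus a morphism $F(\M')\to F(\M)$ is the same as an $\E_X^\infty$-linear map $\M^\infty\to\M'^\infty$.

Consider now $S\x\C$, with coordinates $(s,t;\sigma,\tau)$ on the cotangent bundle. We work where $\tau\ne0$ and identify $\tau$ with $\partial_t$ and $z$ with $\partial_t^{-1}$. Fix $s_0\in S$. Let $B^\infty$ be the ring of series $\sum_{k\in\mathbb Z}a_k(s)\tau^k$ such that, on some neighborhood of $s_0$,
$$|a_k|\le C_\varepsilon\,\varepsilon^k/k!\quad\text{for all }\varepsilon>0,\qquad |a_{-k}|\le C^{k+1}k!\qquad(k\ge0).$$
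Let $B$ be the subring of series with finitely many positive powers of $\tau$, and $B(0)$ the subring with none. These are rings of microdifferential operators. Requiring the series in $z$ to converge, we get subrings $A^\infty$, $A$ and $A(0)$.

So $A(0)$ is the local ring of $S\x\Delta$ at $(s_0,0)$, and $A^\infty$ consists of the holomorphic functions on $z\ne0$ which are $O(e^{\varepsilon|\tau|})$ for all $\varepsilon>0$. The ring $B(0)$ is noetherian and local with the same completion as $A(0)$, hence flat over it. The ring $\D_A$ generated by $A$, $t$ and $\partial_s$ is the ring of meromorphic differential operators on $S\x\Delta$, with $t=-\partial_\tau=z^2\partial_z$.

A holonomic module defined near a point $q$ above $s_0$ is \emph{finite over $S$} if its support meets $\{s=s_0\}$ only at $q$. This is the generic position of \cite{KK}.

\begin{thm}\label{thm:bjork}
Let $\M$ be finite over $S$ at $q$.
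\begin{enumerate}
\item \emph{(\cite[\S5.1]{KK}, \cite[\S4]{KV})} The stalk at $q$ of a lattice of $\M$ is finitely generated over $B(0)$.
\item \emph{(\cite[Th.~8.6.3 and \S8.6]{Bj}; \cite[Th.~5.1.1]{KK} for regular modules)} There is a germ of holonomic $\D_{S\x\C}$-module at the projection of $q$ whose microlocalization is $\M$ near $q$ and is zero at the other points of the projective cotangent fiber.
\end{enumerate}
\end{thm}

On $S\x S^1$, let $\A^{sub}$ be the sheaf of holomorphic functions on sectors which are $O(e^{\varepsilon|\tau|})$ for all $\varepsilon>0$. Let $\A^{dec}$ be the sheaf of those which are $O(e^{-b|\tau|})$ for some $b>0$. The Laplace transform in $t$ identifies the sheaf of real holomorphic microfunctions of the hypersurface $t=c(s)$ with
$$\mathcal C_c=e^{-c(s)\tau}\A^{sub}\big/e^{-c(s)\tau}\A^{dec}$$
(see \cite[Ch.~II, \S1.4]{SKK}, \cite{Aok}, \cite[Ch.~V]{Mal91}). It is an $\E^\infty$-module on which $\D_A$ acts in the obvious way. The ring $B^\infty$ acts by multiplication, through an injective morphism $B^\infty\to\A^{sub}/\A^{dec}$ which sends $B$ to classes of functions of moderate growth.

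\medskip
Let $\gL$ be a closed legendrian analytic subset of an open set of $P^*X$. A point $x$ is \emph{critical} for a function $f$ if $[df(x)]\in\gL$.

\begin{defin}
A \emph{test function} at $p\in\gL$ is a germ $(f,x)$ with $[df(x)]=p$ such that $x$ is an isolated critical point. It is \emph{Morse} if $\gL$ is smooth at $p$ and transversal to the section $[df]$. A \emph{test family} is a germ of holomorphic deformation $(f_s)_{s\in S}$ of a test function.
\end{defin}

There are test functions at every point. Indeed, take coordinates $(x',t)$ with $p=(0;dt)$, and let $f=t+Q(x')$ with $Q$ a quadratic form. A point of $\gL$ with $x'\ne0$ is critical for a set of forms $Q$ of codimension $n-1=\dim\gL$. So for generic $Q$ the critical points with $x'\ne0$ are isolated. On a curve of critical points with $x'=0$, the contact form would force $t$ to be constant.

Let $\M$ be holonomic with support in $\gL$ and let $f$ be a test family. We denote by $G_f(\M)$ the germ of microlocal direct image of $\M\boxtimes\CO_S$ under $(x,s)\mapsto(s,f_s(x))$. It may be computed as follows. Take coordinates $(x',s,t)$ on $X\x S$ with $t=f_s(x)$. For the larger family $f_s+\langle y,x'\rangle$, the functor $G$ applies to $\M\boxtimes\CO_S$ a quantization of the partial Legendre transformation
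\begin{equation}\label{equ:legendre}
y=\xi'/\tau,\qquad u=t+\langle x',y\rangle .
\end{equation}
Then $G_f(\M)$ is the restriction of the result to $y=0$, which is non characteristic.

By \cite[Ch.~II, \S3.3 and \S3.5]{SKK}, $G_f(\M)$ is holonomic and finite over $S$, and $G_f(\M)^\infty$ is functorial in $\M^\infty$. The functor $G_f$ commutes with restriction to submanifolds of $S$. In particular the restriction of $G_f(\M)$ to a point $s$ is the direct sum of the modules $G_{f_s,x}(\M)$, where $x$ runs over the critical points of $f_s$.

If $f$ is a single test function, we call $f+\langle y,x'\rangle$ a \emph{complete family}. Its level sets define a legendrian foliation near $p$, and for such a family $G$ is a quantized contact transformation.

\section{Convergent models}

A germ of connection $V$ at $(s_0,0)$ is of \emph{exponential type} if it has a lattice $V_0$ stable under $t=z^2\partial_z$ and $z\partial_s$. Its exponential factors then have degree at most $1$. We put
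$$\mu V=\E_{S\x\C}\ox_{\D_A}V .$$
This is a sheaf on the part of $\{\tau\ne0\}$ lying above a neighborhood of $s_0$.

\begin{prop}\label{prop:stalk}
The module $\mu V$ is holonomic. Above $s_0$ its support consists of the joint eigenvalues $q_i$ of $(t,z\partial_s)$ on $V_0/(s-s_0,z)V_0$. The natural maps
$$B\ox_AV\to\bigoplus_i(\mu V)_{q_i},\qquad B^\infty\ox_AV\to\bigoplus_i(\mu V)^\infty_{q_i}$$
are bijective.
\end{prop}

\begin{proof}
As $V$ is finitely presented over $\D_A$, $\mu V$ is coherent. Let $\M_0$ be its lattice generated by $V_0$. Then $\M_0/z\M_0$ is a quotient of the coherent sheaf defined by the commuting action of $t$ and $z\partial_s$ on $V_0/zV_0$. So the support is finite over $S$, it lies in $\{q_i\}$ above $s_0$, and $\mu V$ is holonomic. The module $V_0/zV_0$ is the direct sum of its localizations at the $q_i$, hence it maps onto $\bigoplus(\M_0/z\M_0)_{q_i}$. By theorem \ref{thm:bjork}(1) and Nakayama's lemma,
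\begin{equation}\label{equ:onto}
B(0)\ox_{A(0)}V_0\to\textstyle\bigoplus_i(\M_0)_{q_i}
\end{equation}
is surjective. This gives the surjectivity of the first map.

Put $E=\bigoplus\E_{q_i}$ and choose $r$ generators of $V_0$. The surjectivity of (\ref{equ:onto}) reads $E(0)^r=B(0)^r+E(0)^{r'}\rho$, where $\rho$ is a matrix of relations between the generators. These spaces are countable inductive limits of Banach spaces. Call a sequence bounded if it is bounded in one of these Banach spaces. By Grothendieck's factorization theorem, a bounded sequence on the left comes from bounded sequences on the right.

Now the operators of infinite order are exactly the sums of an operator of finite order and a series $\sum_{k\ge1}c_k\partial_t^kP_k$, where $(P_k)$ is a bounded sequence of order $0$ and the scalars $c_k$ satisfy $(k!|c_k|)^{1/k}\to0$. To obtain this form, expand the symbol of the adjoint operator into homogeneous parts. Decomposing each $P_k$, we get $(E^\infty)^r=(B^\infty)^r+(E^\infty)^{r'}\rho$. So the second map is surjective.

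Let $u\in B^\infty\ox V$ have image zero. Its image is then zero above a neighborhood of $s_0$. Choose $s'$ in this neighborhood where $V$ is good and has a basis $e_j$, and write $u=\sum u_je_j$. The factors are $g_i=-c_i(s)\tau+\cdots$. The solutions $v_i$ of theorem \ref{thm:stokes}(2) give $\D_A$-linear maps $V\to\mathcal C_{c_i}$, hence $\E^\infty$-linear maps on $(\mu V)^\infty$. Therefore $\sum_ju_j\,e^{c_i\tau}v_i(e_j)=0$ in $\A^{sub}/\A^{dec}$. The matrix $(e^{c_i\tau}v_i(e_j))$ is invertible over $\A^{sub}$, so $u=0$ near $s'$. As $V$ is projective, $u=0$ by analytic continuation. Thus both maps are injective.

By flatness, (\ref{equ:onto}) is now bijective. Reducing it modulo $z$, we see that each $q_i$ is in the support.
\end{proof}

The next lemma is a form with parameters of a convergence theorem of Ramis \cite{Ram}.

\begin{lem}\label{lem:conv}
Let $T$ be an $r\x r$ matrix over $A(0)$ with $T(s_0,0)$ nilpotent. If $w\in(B^\infty)^r$ satisfies $z^2\partial_zw=Tw$, then $w\in(A^\infty)^r$.
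\end{lem}

\begin{proof}
Write $w=w_++w_-$, where $w_+$ collects the nonnegative powers of $\tau$. Then $h=(z^2\partial_z-T)w_-$ has entries in $zB(0)$. It is also equal to $-(z^2\partial_z-T)w_+$, so its entries are in $zA(0)$. The Borel transform $z^k\mapsto\zeta^{k-1}/(k-1)!$ gives
$$(\zeta-T(s,0))\,\hat w_-=\hat T*\hat w_-+\hat h .$$
Here $\hat T$ is the transform of $T-T(s,0)$. The functions $\hat T$ and $\hat h$ are entire of exponential type, uniformly in $s$, and $\hat w_-$ is holomorphic on a disc $|\zeta|<2\varrho$. For $s$ close to $s_0$, the eigenvalues of $T(s,0)$ have modulus less than $\varrho/2$. On $|\zeta|\ge\varrho$ we then have a Volterra equation of the second kind with holomorphic data. So $\hat w_-$ is entire, and Gronwall's lemma shows that it is of exponential type uniformly in $s$. This means that $w_-$ converges.
\end{proof}

We say that $V$ is \emph{centered} at $q$ if $q$ is its only joint eigenvalue above $s_0$.

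\begin{thm}\label{thm:model}
The functor $\mu$ is an equivalence between connections of exponential type centered at $q$ and germs at $q$ of holonomic modules finite over $S$. Moreover,
$$\Hom_{\D_A}(V,A^\infty\ox_AV')\simeq\Hom_{\E^\infty}\big((\mu V)^\infty,(\mu V')^\infty\big)_q .$$
\end{thm}

\begin{proof}
Put $H=\Hom_A(V,V')$. By proposition \ref{prop:stalk}, the morphisms of finite order and of infinite order are the horizontal sections of $B\ox H$ and of $B^\infty\ox H$. On $V_0/zV_0$ and $V'_0/zV'_0$, the operator $t-t(q)$ satisfies a monic equation over $\CO_S$ whose other coefficients vanish at $s_0$. Hence $t$ satisfies such an equation, modulo $z$, on the lattice of the dual of $H$ generated by $V_0\ox\Hom(V'_0,A(0))$.

Let $\lambda$ be a minimal system of generators of this lattice. We have $t\lambda=T\lambda$ with $T(s_0,0)$ nilpotent. If $\psi\in B^\infty\ox H$ is horizontal, lemma \ref{lem:conv} applies to $\lambda(\psi)$. Since $\lambda$ makes $H$ a direct summand of a free module, $\psi\in A^\infty\ox H$. As $A^\infty\cap B=A$, this proves both assertions on morphisms.

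Let now $\M$ be finite over $S$, and let $\N$ be given by theorem \ref{thm:bjork}(2). We may assume that $\N$ is defined on the product of $S$ by a disc, and that its singular support $Y$ is finite over $S$ and stays away from the boundary of the disc. The symbol $\tau$ does not vanish on its characteristic variety outside the zero section. So after a shift, a good filtration $\N_j$ satisfies the following: $\N_0=\N$ outside $Y$, and $\partial_t:\gr_j\N\to\gr_{j+1}\N$ is bijective for $j\ge1$.

Outside $Y$, $\N$ is a flat bundle. We extend it to $S\x\PP^1$ with a logarithmic pole at infinity, and extend all the $\N_j$ by the same logarithmic lattice. Twisting this lattice, we may assume that $H^1(\{s_0\}\x\PP^1,\N_0)=0$.

The modules $W_j=H^0(\{s_0\}\x\PP^1,\N_j)$ are finite over $\CO_{S,s_0}$, and $W_j/W_{j-1}=H^0(\gr_j\N)$ for $j\ge1$. Hence $W_{j+1}=W_j+\partial_tW_j$ for $j\ge1$. The operators $\partial_s$, $\partial_t$ and $\partial_tt$ are logarithmic at infinity, so they send $W_j$ into $W_{j+1}$.

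Let $W$ be the module of sections of $\N$ with a pole of any order at infinity. Since $\partial_t$ lowers the order of the pole, each element of $W$ is sent into $\bigcup W_j$ by a power of $\partial_t$. Therefore $V=A\ox_{\CO_S[\tau]}W$ is generated over $A$ by $W_1$, and it is a $\D_A$-module. The $A(0)$-module $\sum_jA(0)z^jW_j$ is generated by $zW_1$ and is stable under $z\partial_s$ and $t=z\,\partial_tt$. So $V$ is a connection of exponential type. By Serre's theorems relative to $S$ we have $\CO_{S\x\C}\ox_{\CO_S[t]}W=\N$, whence $\mu V=\E\ox_\D\N=\M$.
\end{proof}

We call $V$ the \emph{model} of $\M$. Proposition \ref{prop:stalk}, applied at $s_0$ and at the nearby points, gives at once the following. The last assertion goes back to \cite[\S1.2]{KK}.

\begin{cor}\label{cor:model}\
\begin{enumerate}
\item The functor $\mu$ commutes with restriction to submanifolds of $S$.
\item The formal completion of the model of $\mu V$ at a point above $s$ is a direct summand of the formal completion of $V$ at $s$.
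\item If $\M$ is holonomic, a section of $\M^\infty$ which lies in $\M$ on a dense open subset of the support lies in $\M$.
\end{enumerate}
\end{cor}

Suppose that $S$ is a point and let $c\in\C$. We denote by $\Sol(V)_{\preceq c}$ the solutions with values in $e^{-c\tau}\A^{sub}$, by $\Sol(V)_{\prec c}$ those with values in $e^{-c\tau}\A^{dec}$, and by $\gr_c\Sol(V)$ the quotient. This is the \emph{coarse filtration}.

\begin{lem}\label{lem:gr}
Let $V_c$ be the model of $\mu V$ at $t=c$. There is a canonical isomorphism $\gr_c\Sol(V)\simeq\Sol(V_c)$, compatible with the Stokes filtrations and with morphisms over $A^\infty$. In a family, it is locally constant wherever $V$ is good and the values $c_i(s)$ are distinct.
\end{lem}

\begin{proof}
The natural map $\gr_c\Sol(V)\to\Hom_{\D_A}(V,\mathcal C_c)=\Hom_\E(\mu V,\mathcal C_c)$ is bijective, with or without parameters. Indeed, theorem \ref{thm:stokes}(2) reduces this to rank one. There it follows by integrating an exponentially small right-hand side, from infinity or from a finite point according to the growth of $e^{g+c\tau}$.

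The same holds for $V_c$, which gives the isomorphism. It is compatible with morphisms over $A^\infty$ because $\mathcal C_c$ is an $\E^\infty$-module. Finally, the stalk of $\mu V$ at $c$ is generated over $B$ by $V$ and also by $V_c$. So on both sides a solution is in the step $\le g$ exactly when it sends this stalk to classes of the form $e^g\cdot(\text{moderate})$.
\end{proof}

For a test family $f$, let $V_f(\M)$ be the model of $G_f(\M)$, and put $T_f=\Sol(V_f(\M))$. When $S$ is a point we write $\phi_f$ instead of $T_f$. By corollary \ref{cor:model} and lemma \ref{lem:gr}, each fiber $T_{f,s}$ has a coarse filtration with
\begin{equation}\label{equ:gr}
\gr_cT_{f,s}=\bigoplus_{x\text{ critical},\ f_s(x)=c}\phi_{f_s,x}.
\end{equation}
By theorem \ref{thm:model}, the local system $T_f$, its coarse filtrations and the isomorphisms (\ref{equ:gr}) are functorial in $\M^\infty$. They depend only on $F=F(\M)$, and we write $T_f(F)$ and $\phi_f(F)$. On the other hand, the Stokes filtrations depend on $\M$.

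\begin{rem}\label{rem:top}
These are the usual topological objects. Suppose that $F$ comes from a perverse sheaf. By the local direct image theorem \cite{SS} and the topological description of the Laplace transform \cite[Ch.~XII]{Mal91}, \cite{DHMS}, $\phi_f(F)$ is the local system of vanishing cycles, with stalk the cohomology of $F$ at $x$ with supports in $\mathrm{Re}\,\tau(f-f(x))\ge0$. Similarly $T_f(F)$ is the local system of Lefschetz thimbles in a Milnor ball, and the coarse filtration is given by the half-planes $\mathrm{Re}\,\tau(f_s-c)\ge0$. By theorem \ref{thm:bjork}(2), any $F$ comes locally from a perverse sheaf after a Legendre transformation. Composing $f$ with the phase of this transformation reduces the general case to the previous one.
\end{rem}

\section{Stokes structures}

We first give an invariant meaning to exponential factors along $\gL$. Related truncated lagrangian germs appear in \cite{Kon,Moc26}.

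Let $\CO(k)$ be the sheaf of functions on $T^*X$, outside the zero section, which are homogeneous of rational degree $k$. Let $\CS=\bigoplus_{-1<k\le0}\CO(k)$, where the terms of degree $\le-1$ are dropped from products. Let $\mathfrak n=\bigoplus_{0<k<1}\CO(k)$, where the terms of degree $\le0$ are dropped from Poisson brackets. For a fixed denominator, $\mathfrak n$ is a nilpotent Lie algebra which acts on $\CS$ by nilpotent derivations. Assume that $\gL$ is smooth, and let $I_\gL\subset\CS$ be the ideal of the cone over $\gL$.

\begin{defin}
An \emph{exponent} along $\gL$ is an ideal of $\CS$ which is locally of the form $\exp(\ad h)I_\gL$ with $h\in\mathfrak n$.
\end{defin}

A homogeneous symplectic chart $(s,t;\sigma,\tau)$ with $\tau\ne0$ is \emph{adapted} if in this chart $\gL$ is the conormal bundle to a hypersurface $t=c(s)$.

\begin{lem}\label{lem:exp}
In an adapted chart, the exponents are the ideals
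$$J_g=\big(t+\partial_\tau g,\ (\sigma-\partial_sg)/\tau\big),\qquad g=-c(s)\tau+\textstyle\sum_{0<k<1}g_k(s)\tau^k,$$
and $J_g$ determines $g$. If $J_g\ne J_{g'}$, the leading term $\delta(J_g,J_{g'})$ of $g-g'$ is a function on the cone over $\gL$ which does not depend on the chart.
\end{lem}

\begin{proof}
As a graded space, $\mathfrak n$ is the direct sum of two subalgebras: the algebra $\mathfrak a$ of functions of $(s,\tau)$, and the algebra $\mathfrak i$ of functions vanishing on $\gL$. By nilpotency, $\exp\mathfrak n=\exp\mathfrak a\cdot\exp\mathfrak i$. The group $\exp\mathfrak i$ fixes $I_\gL$, and $h\in\mathfrak a$ sends it to $J_{-c\tau+h}$. The class of $t$ modulo $J_g$ gives back $\partial_\tau g$, hence $g$.

Let $k$ be the degree of $\delta$, and let $a\in J_g$ have $a_0$ as its part of degree $0$. The class of $a$ in $\CS/J_{g'}$ has degree at most $k-1$, and its term of degree $k-1$ is $\{\delta,a_0\}|_\gL$. This characterizes $k$ and $d\delta$, hence $\delta$ by Euler's relation.
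\end{proof}

Let $(f,x)$ be a Morse test function and $J$ an exponent. By transversality, the equations $a\big(x(\tau),\tau\,df(x(\tau))\big)=0$ for $a\in J$ have a unique solution $x(\tau)=x+\sum_{-1<k<0}x_k\tau^k$ modulo $\tau^{-1}$. The \emph{stationary phase} of $J$ for $f$ is the exponential factor $g_{J,f}$ defined by
$$\partial_\tau g_{J,f}=-f(x(\tau))\quad\text{modulo }\tau^{-1}.$$
The chart (\ref{equ:legendre}) attached to $f$ is adapted. If $J=J_g$ in this chart, the definition gives
\begin{equation}\label{equ:phase}
g_{J,\,f+\langle y,x'\rangle}(\tau)=g(y,\tau).
\end{equation}
So the stationary phases for a complete family determine $J$, and the leading term of $g_{J,f}-g_{J',f}$ is the value of $\delta(J,J')$ at $\tau\,df(x)$.

A closed subset of $\gL$ is \emph{thin} if it is locally contained in a nowhere dense analytic subset.

\begin{defin}\label{def:structure}
Let $F$ be a microlocal perverse sheaf with support $\gL$. A \emph{Stokes structure} on $F$ is given on a smooth open subset $\gL^\circ\subset\gL$ with thin complement. It consists of:
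\begin{enumerate}
\item a locally constant finite set $\mathcal I$ of exponents on the cone over $\gL^\circ$, such that $\delta(J,J')$ vanishes nowhere when $J\ne J'$;
\item for each Morse test function $f$ at a point of $\gL^\circ$, a Stokes filtration on $\phi_f(F)$ whose factors are exactly the $g_{J,f}$ for $J\in\mathcal I$.
\end{enumerate}
For each deformation of such a function, these filtrations must form a Stokes filtration of $T_f(F)$ on $S\x S^1$.

Two structures which agree outside a thin set are identified. A \emph{morphism} is a morphism of microlocal perverse sheaves which preserves the filtrations outside a thin set.
\end{defin}

In fact one function at each point carries all the information.

\begin{lem}\label{lem:one}
Suppose that two Stokes structures have the same exponents at $p$ and agree for one Morse test function at $p$. Then they agree for all Morse test functions at $p$.
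\end{lem}

\begin{proof}
If $f_0$ and $f_1$ are Morse test functions at $p$, so is $(1-s)f_0+sf_1$ for all but finitely many $s\in\C$. We apply theorem \ref{thm:stokes}(3) to this family.
\end{proof}

Let $f$ be any test family. A value $s$ is \emph{ordinary} if all the critical points of $f_s$ are Morse and lie in $\gL^\circ$. For such a value, a Stokes structure refines the coarse filtration of $T_{f,s}(F)$. Namely, if $g=-c\tau+\cdots$ has degree at most $1$, the step $\le g$ is the inverse image, in the step $\preceq c$, of the step $\le g$ of (\ref{equ:gr}). We call this the \emph{total filtration}.

\begin{defin}\label{def:adm}
A Stokes structure is \emph{admissible} if, for some choice of $\gL^\circ$, every test family has a representative with the following property. On each germ of smooth curve in $S$ whose points other than the center are ordinary, the total filtration of $T_f(F)$ is resolvable.
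\end{defin}

\begin{prop}\label{prop:structure}
Let $\M$ be a holonomic module. The Stokes filtrations of the connections $V_f(\M)$, for $f$ Morse, define an admissible Stokes structure on $F(\M)$. It is functorial in $\M$.
\end{prop}

\begin{proof}
Let $\E_N=\bigoplus_{j=0}^{N-1}\E\,\partial_t^{j/N}$ be the ring of microdifferential operators with orders in $\frac1N\mathbb Z$. The principal symbols identify $\E_N(0)/\E_N(-1)$ with the part $\CS_N$ of $\CS$ with denominator $N$. A quantized contact transformation extends to $\E_N$ and acts on this quotient through the underlying contact transformation.

Say that $\M$ is \emph{good} at a smooth point of $\gL$ if, for some $N$, the module $\E_N\ox\M$ has an $\E_N(0)$-lattice $\CL$ such that
\begin{equation}\label{equ:lattice}
\CL/\E_N(-1)\CL\simeq\textstyle\bigoplus_i\CS_N/J_i ,
\end{equation}
where the $J_i$ are exponents and $\delta(J_i,J_j)$ does not vanish when $J_i\ne J_j$. This condition involves no chart. We claim that in any adapted chart it means that the model $V$ is good with factors $g_i$, where $J_i=J_{g_i}$.

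Suppose that $V$ is good. Truncating a formal basis, we get a convergent basis of $A[z^{1/N}]\ox V$ which satisfies (\ref{equ:good}). It spans a lattice stable under $t$ and $z\partial_s$. By the bijectivity of (\ref{equ:onto}), its span $\CL$ over $B(0)[z^{1/N}]$ is an $\E_N(0)$-lattice. Relations (\ref{equ:good}) say that $J_i$ kills $e_i$ modulo $z\CL$, which gives (\ref{equ:lattice}).

Conversely, a lattice $\CL$ satisfying (\ref{equ:lattice}) is finite over $B(0)$ by theorem \ref{thm:bjork}(1). It has no $z$-torsion, and $\CL/z\CL$ is free over $\CO_S[z^{1/N}]/(z)$. So the generators of the summands lift to a basis of $\CL$ over $B(0)[z^{1/N}]$, and this basis satisfies (\ref{equ:good}). The claim is proved.

Near any point of $\gL$, choose a complete family $f$. Outside a nowhere dense analytic subset of $S$, the connection $V_f(\M)$ is good and the projection of $\gL$ to $S$ is \'etale. By corollary \ref{cor:model}(2) and the claim, $\M$ is good at the corresponding points. So the set $\gL^\circ$ of good points has thin complement. We take for $\mathcal I$ the set of the $J_i$.

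Let $f$ be a deformation of a Morse test function at a good point. The module $\M\boxtimes\CO_S$ is good, with exponents generated by the $J_i$ and $\sigma/\tau$. The chart (\ref{equ:legendre}) on $X\x S$ is adapted, so the model is good in this chart. Restricting it to $y=0$, we find that $V_f(\M)$ is good with factors $g_{J_i,f_s}$. Hence we have a Stokes structure, and it is clearly functorial.

Finally let $f$ be any test family. By lemma \ref{lem:gr}, the total filtration at an ordinary value $s$ is the Stokes filtration of the fiber of $V_f(\M)$. On a curve $C$ it comes from the connection $V_f(\M)|_{C\x\Delta}$, so it is resolvable.
\end{proof}

\section{The correspondence}

We begin with two local statements, each of which involves only one complete family.

\begin{prop}\label{prop:ff}
Let $\M$ and $\M'$ be holonomic near $p$, and let $f$ be a complete family at $p$ for the union of their supports. Let $\psi:\M^\infty\to\M'^\infty$ be $\E_X^\infty$-linear. Suppose that, for $s$ in a dense open set, $\psi$ preserves the Stokes filtrations of the $\phi_{f_s,x}$ at all the critical points. Then $\psi(\M)\subset\M'$ near $p$.
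\end{prop}

\begin{proof}
By theorem \ref{thm:model}, $G_f(\psi)$ comes from a morphism $V_f(\M)\to A^\infty\ox V_f(\M')$. On each fiber this morphism preserves the coarse filtration. For $s$ in the dense set it also preserves the filtrations of the graded pieces (\ref{equ:gr}), hence the whole Stokes filtration. By lemma \ref{lem:baire} it is meromorphic, so $G_f(\psi)$ has finite order. The same is true of $\psi$, since $G_f$ is a quantized contact transformation.
\end{proof}

\begin{prop}\label{prop:construct}
Let $\R$ be regular holonomic near $p$, and let $f$ be a complete family at $p$. Let $Z\subset S$ be a hypersurface outside which all the critical points are Morse. Suppose that, over $S\setminus Z$, the local systems $\phi_{f_s,x}$ carry Stokes filtrations with parameters, whose factors are the sums of $-f_s(x)\tau$ and of terms of degree less than $1$. Suppose also that the total filtration is resolvable on each germ of smooth curve not contained in $Z$.

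Then there is a holonomic $\M\subset\R^\infty$ near $p$, with $\M^\infty=\R^\infty$, which induces these filtrations outside a hypersurface of $S$.
\end{prop}

\begin{proof}
Put $V'=V_f(\R)$ and $T=\Sol(V')$. The support of $G_f(\R)$ is generically the union of the conormal bundles to the graphs of the critical values $c_i(s)$. Distinct critical points give distinct points of this support, so the $c_i$ are generically distinct. We enlarge $Z$ so that outside $Z$ the $c_i$ are distinct and $V'$ is good.

The coarse filtration of $T$ then splits locally on $(S\setminus Z)\x S^1$. By lemma \ref{lem:gr}, its graded pieces are the given filtered local systems, which also split locally. The factors of different pieces differ by $(c_j-c_i)\tau+\cdots$, so together they form a good set. Thus the total filtration is a Stokes filtration over $S\setminus Z$.

By proposition \ref{prop:extend}, it comes from a connection $V$ of exponential type with $\Sol(V)=T$. The support of $\mu V$ is legendrian and finite over $S$, so it is the closure of its part above $S\setminus Z$. That part is the union of the conormal bundles to the graphs of the $c_i$. Hence $V$ is centered at the same point as $V'$.

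The equality $\Sol(V)=\Sol(V')$ defines an isomorphism $\Psi$ between $V$ and $V'$ on $S\x\Delta^*$. Locally on $(S\setminus Z)\x S^1$, theorem \ref{thm:stokes}(2) gives its matrix in the form
$$H\cdot\mathrm{diag}(e^{g_i})\cdot C\cdot\mathrm{diag}(e^{-g'_j})\cdot H'^{-1},$$
where $C$ is constant. The two connections have the same coarse filtration, so $e^{g_i-g'_j}\in\A^{sub}$ whenever $C_{ij}\ne0$. Therefore $\Psi=O(e^{\varepsilon|\tau|})$ for all $\varepsilon>0$, uniformly on compact subsets of $S\setminus Z$.

Choose coordinates on $S$ such that the product of a circle $|s_1|=\varrho$ by a small polydisc avoids $Z$. We apply the maximum principle in $s_1$ to the coordinates of $\Psi$, and the estimate extends to a neighborhood of $s_0$. The same argument applies to $\Psi^{-1}$. So $\Psi$ is an isomorphism $A^\infty\ox V\simeq A^\infty\ox V'$.

By theorem \ref{thm:model} we obtain $(\mu V)^\infty\simeq G_f(\R)^\infty$. We define $\M$ by $G_f(\M)=\mu V$. It induces the given filtrations by lemma \ref{lem:gr}.
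\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a complex manifold and $\Omega$ an open subset of $P^*X$. The functor of proposition \ref{prop:structure} is an anti-equivalence from the category of holonomic $\E_X$-modules on $\Omega$ to the category of microlocal perverse sheaves on $\Omega$ with an admissible Stokes structure.

Moreover, a Stokes structure is admissible as soon as the condition of definition \ref{def:adm} holds for one complete family at each point.
\end{thm}

\begin{proof}
The functor is faithful because $\M\subset\M^\infty$. By theorem \ref{thm:KK}, a morphism in the second category is a map $\psi:\M^\infty\to\M'^\infty$ which preserves the filtrations outside a thin set. For a complete family, the values of $s$ which are ordinary for both modules and avoid this set form a dense open set. So $\psi$ has finite order by proposition \ref{prop:ff}, and the functor is full.

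Let $F$ carry a Stokes structure which satisfies the condition for one complete family $f$ at each point. Let $\R$ be the regular module of $F$. The values of $s$ which are not ordinary lie in a hypersurface, so proposition \ref{prop:construct} gives a module $\M\subset\R^\infty$ near each point. Outside a thin set, its Stokes structure agrees with the given one on the members of $f$. By (\ref{equ:phase}) the two structures have the same exponents, and by lemma \ref{lem:one} they are equal.

By full faithfulness, two such local submodules of $\R^\infty$ coincide where both are defined. They glue to a holonomic module on $\Omega$ with the given Stokes structure. In particular this structure is admissible, by proposition \ref{prop:structure}.
\end{proof}

\section{Application to $\D$-modules}\label{sect:D}

In this section $\E_X$ is a sheaf on $T^*X$, equal to $\D_X$ on the zero section. We reduce to theorem \ref{thm:main} by adding a variable, as in the appendix of \cite{KK}.

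Let $\wt X=X\x\C$ with cotangent coordinates $(x,w;\xi,\omega)$. We identify $T^*X$ with the subset $\{w=0,\ \omega\ne0\}$ of $P^*\wt X$. Let $\K=\E_{\wt X}/\E_{\wt X}w$, and let $\delta$ be the class of $1$. For a coherent $\E_X$-module $\N$ on a conic open set, put $\wt\N=\K\ox_{\E_X}\N$. This functor is exact and does not change the support. We have $G_{w+f}(\wt\N)=G_f(\N)$ when $df\ne0$, and we take this as the definition of $G_f(\N)$ when $df=0$.

Let $F$ be a perverse sheaf on $X$, let $\R$ be the regular holonomic $\D_X$-module whose solution complex is $F$ \cite{Kas,Meb}, and let $\gL\subset T^*X$ be its characteristic variety. A \emph{Stokes structure} on $F$ is a Stokes structure on its microlocalization. We require the cone over the excluded set to be thin in $\gL$ near the zero section as well.

A point $x$ is now critical for $f$ if $df(x)\in\gL$, and the value $df(x)=0$ is allowed for test functions. At a Morse point with $df(x)=0$ near which $F$ is a local system, $\phi_f(F)$ receives the filtration with the single factor $-f(x)\tau$. Such points are allowed for ordinary values of $s$. \emph{Admissibility} refers to all these test families. By remark \ref{rem:top}, everything is defined in terms of vanishing cycles and thimbles of $F$.

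\begin{thm}\label{thm:D}
The category of holonomic $\D_X$-modules is anti-equivalent to the category of perverse sheaves on $X$ with an admissible Stokes structure. The perverse sheaf attached to $\M$ is $\mathrm{R}\mathcal Hom_{\D_X}(\M,\CO_X)$.
\end{thm}

\begin{lem}\label{lem:pr}
Let $\N$ be a coherent $\E_X$-module near $p\in T^*X$, and let $\gamma$ be the orbit of $p$ under the unit circle. There are maps $\pr_k:\Gamma(\gamma,\wt\N^\infty)\to\N_p^\infty$ for $k\in\mathbb Z$, functorial in $\N^\infty$ and compatible with restriction to nearby orbits, such that:
\begin{enumerate}
\item $\pr_0(\delta\ox m)=m$;
\item $\pr_k$ sends $\Gamma(\gamma,\wt\N)$ into $\N_p$;
\item a section of $\wt\N$ on $\gamma$ which is killed by all the $\pr_k$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
A section of $\K^\infty$ has a unique symbol $\sum_jp_j(x,\xi/\omega)\omega^j$. Near $\gamma$, the Fourier expansion writes $p_j$ as a sum of functions $p_{j,l}$ homogeneous of degree $l$. We let $\pr_k$ be the coefficient of $\omega^k$, that is the operator with symbol $\sum_lp_{k+l,l}(x,\xi)$. By Cauchy's inequalities it belongs to $\E_X^\infty$, and it has finite order if the section has. The map $\pr_k$ is right $\E_X^\infty$-linear.

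The group $H^1(\gamma,\cdot)$ vanishes for $\K^\infty$, for $\K$ and for the steps of its filtration by the order. Indeed $\gamma$ is a point or a circle. On a circle the Cousin problem is solved by a Cauchy integral, which preserves the bounds on the $p_j$. Using a finite free resolution of $\N$ we get $\Gamma(\gamma,\wt\N^\infty)=\Gamma(\gamma,\K^\infty)\ox\N_p$, and likewise for $\wt\N$. This defines $\pr_k$ and gives (1) and (2).

A good filtration of $\N$ induces one of $\wt\N$, each graded piece of which is $\CO_{T^*X}\ox_{\gr\E_X}\gr\N$. A nonzero section of $\wt\N$ on $\gamma$ has an order $j$ and a nonzero symbol in this coherent sheaf. This symbol has a nonzero Fourier component of some degree $l$, which is the class in $\gr_l\N$ of the image of the section by $\pr_{j-l}$. This proves (3).
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:D}]
Let $\M$ be holonomic. Outside the zero section, $\wt\M$ is good exactly where $\M$ is, because $G_{f+yw}(\wt\M)=G_f(\M)\boxtimes\CO$ and $y$ is a parameter. So proposition \ref{prop:structure}, applied to $\wt\M$, gives the thinness and the admissibility required of the Stokes structure of $\M$.

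By \cite{KK}, a morphism between the solution complexes is a $\D_X^\infty$-linear map $\psi:\M^\infty\to\M'^\infty$. Suppose that it preserves the filtrations. By theorem \ref{thm:main} it has finite order outside the zero section. This is also true where both modules are $\CO_X$-coherent, since there $\M'^\infty=\M'$. So $\wt\psi$ has finite order on a dense open subset of the support, hence everywhere by corollary \ref{cor:model}(3). Applying $\pr_0$ we get $\psi(\M)\subset\M'$. Thus the functor is fully faithful, and it is enough to construct modules locally.

Let $F$ carry an admissible Stokes structure. Outside the zero section, theorem \ref{thm:main} gives a holonomic submodule $\N$ of $\E_X^\infty\ox\R$. We extend $\N$ by $\R$ at the points of the zero section where $F$ is a local system. It is then defined on a dense open subset $\gL'$ of $\gL$.

Let $q$ be a point of the zero section, with coordinates $x=0$. For a generic quadratic form $Q$, the family $w+Q(x)+\langle y,x\rangle$ is complete for $\wt\R$ at $q$, by the dimension count of section 2. Proposition \ref{prop:construct} gives a holonomic $\CP\subset\wt\R^\infty$ near $q$ with $\CP^\infty=\wt\R^\infty$. By proposition \ref{prop:ff}, $\CP=\wt\N$ on $\gL'$.

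Let $u_i$ be finitely many generators of $\CP$ on a circle-invariant neighborhood of $q$, and put $m_{ik}=\pr_k(u_i)$. These are sections of $\R^\infty$, and they belong to $\N$ on $\gL'$ by lemma \ref{lem:pr}(2). By corollary \ref{cor:model}(3), the sections $\delta\ox m_{ik}$ belong to $\CP$. They generate a coherent submodule $\CP'$.

On $\gL'$ we have $\CP/\CP'=\wt{\N'}$, where $\N'$ is the quotient of $\N$ by the submodule generated by the $m_{ik}$. The classes of the $u_i$ are killed by all the $\pr_k$, so they vanish by lemma \ref{lem:pr}(3). The support of $\CP/\CP'$ is thus too small to be legendrian, and $\CP'=\CP$.

Consequently there is a finitely generated $\D_X$-submodule $\M$ of the stalk of $\R^\infty$ such that $\wt\M_q\to\CP_q$ is surjective. This map commutes with the $\pr_k$, so it is injective by lemma \ref{lem:pr}(3). Hence $\wt\M\simeq\CP$ and $\M$ is holonomic. By lemma \ref{lem:pr}(1), the map $\M^\infty\to\R^\infty$ is a retract of the isomorphism $\wt\M^\infty\to\wt\R^\infty$, so it is an isomorphism. For the same reason the microlocalization of $\M$ is $\N$. So $\M$ has $F$ as its solution complex and induces the given Stokes structure.
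\end{proof}

\section{Examples and a counterexample}

\begin{ex}
If $\dim X=1$, a complete family has no parameter and every Stokes structure on $P^*X$ is admissible. Germs of holonomic $\E_X$-modules at $t=0$ correspond to local systems on a circle with a Stokes filtration whose factors have degree less than $1$. This is the description of \cite{Mal91}.
\end{ex}

\begin{ex}
At a generic point of its support, a regular module has a lattice stable under the operators of order $1$ whose symbol vanishes on $\gL$. So its only exponent is $I_\gL$. By theorem \ref{thm:main}, this property characterizes the regular modules, and for them the theorem reduces to the correspondence of \cite{Was}.
\end{ex}

\begin{ex}
The counterexample of \cite{Lau} is the $\D$-module on $\C^2$ defined by the operators $s\partial_s^2+2\partial_s+\partial_t$ and $t\partial_t+s\partial_s+3$. It is regular along each point of the parabola $t=s^2$, but not along the parabola. The second operator shows that the exponent on the conormal bundle to the origin is trivial. On the conormal bundle to $t=0$, the first operator is a Bessel operator, and the exponents are given by $g=\pm2(-s\tau)^{1/2}$ for $s\ne0$. By theorem \ref{thm:D}, the perverse sheaf and this one filtration determine the module.
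\end{ex}

We end by showing that admissibility is not automatic, even when the support is smooth and the exponents are meromorphic. Let $S$ be a disc, $X=S\x\C$, and let $\gL$ be the conormal bundle to $t=0$. For a holomorphic function $a(s)$, consider the connection of rank two
$$V^a=A[z^{1/2}]\,e^{a(s)\tau^{1/2}} .$$
It is of exponential type, and $\mu V^a$ is supported by $\gL$. Since $e^{a\tau^{1/2}}$ is invertible in $A^\infty[z^{1/2}]$, we have $F(\mu V^a)\simeq F(\mu V^0)$ wherever $a$ is defined. So any holomorphic function $a$ without zeros on $S\setminus\{0\}$ defines a Stokes structure on $F(\mu V^0)$ over the whole of $\gL$.

\begin{prop}
This Stokes structure is admissible if and only if $a$ is holomorphic at $0$. In particular it is not admissible for $a=1/s$.
\end{prop}

\begin{proof}
If $a$ is holomorphic, the structure comes from $\mu V^a$. Conversely, if it is admissible, theorem \ref{thm:main} extends $\mu V^a$ across $s=0$. The model of the extension is a connection on $S\x\Delta$ which is equal to $V^a$ for $s\ne0$. After the ramification $z=\zeta^2$, its canonical lattice is coherent and stable under $\zeta^2\partial_\zeta$. Modulo $\zeta$, this operator is an endomorphism of a coherent $\CO_S$-module, with eigenvalues $\pm a(s)$ for $s\ne0$. Hence $a$ is bounded near $0$.
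\end{proof}

\end{document}
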